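\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1,T5]{fontenc}
\usepackage{hyperref}

\title[The rank of the stable stems]{A polynomial lower bound for the rank of the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{conj}{Conjecture}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\field}{\mathbb{F}_2}
\newcommand{\cala}{\mathscr{A}}
\newcommand{\calc}{\mathscr{C}}
\newcommand{\calh}{\mathscr{H}}
\newcommand{\ext}{\mathrm{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sph}{\mathbb{S}}
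\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\MUR}{MU_{\mathbb{R}}}

\begin{document}

\begin{abstract}
Let $Y$ be a non-trivial finite $2$-local spectrum, for instance the sphere, and write $\rk \pi_n(Y)$ for the minimal number of generators of its $n$th homotopy group. We prove that, for each $\varepsilon>0$ and all large $x$, there is an $n\leq x$ with $\rk\pi_n(Y)\geq x^{1/12-\varepsilon}$. The same bound follows for the groups of homotopy spheres.

The elements come from elementary abelian $2$-groups, through an iterated transfer and Mahowald's construction of $\eta_j$. With coefficients in a finite complex with few cells, they are detected in the Adams spectral sequence by one fixed class times monomials in the classes $h_j$.
\end{abstract}

\maketitle

\section{Introduction}

The stable stems $\pi_n(\sph)$ sit between two classical maps, the iterated transfer and the Hurewicz homomorphism:
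\begin{equation}\label{eqn:two_maps}
\pi_n\big(\Sigma^\infty B(\mathbb{Z}/2)^{s}_+\big)\longrightarrow \pi_n(\sph)\longrightarrow H_n(Q_0S^0;\field),\qquad n>0.
\end{equation}
Their counterparts on the $s$-line of the Adams spectral sequence are Singer's algebraic transfer \cite{S} and the Lannes--Zarati morphism \cite{LZ}. H{\uhorn}ng and Powell \cite{HP} showed that the composite of these algebraic maps is zero in positive stems when $s>2$, with coefficients in any unstable module. This is a weak algebraic form of Curtis's spherical class conjecture \cite{Cu}, for which a proof has recently been given in \cite{OAI}. Thus the second map in (\ref{eqn:two_maps}) sees almost nothing of the stable stems.

The subject of this paper is the size of the part that it does not see. On the algebraic side there are many candidates, since the image of Singer's transfer contains all products of the classes $h_j\in\ext_{\cala}^{1,2^j}(\field,\field)$. The difficulty is to turn these into homotopy classes. Only finitely many of the $h_j$ and of the $h_j^2$ survive \cite{A,HHR}. On the other hand, Mahowald \cite{M} proved that $h_1h_j$ detects an element $\eta_j$ for each $j\geq3$.

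Computation suggests that the stable stems are large.

\begin{conj}[Isaksen, Wang and Xu \cite{IWX}]\label{conj:IWX}
The logarithm of the product of the orders of the $2$-primary groups $\pi_n(\sph)$, $0<n\leq x$, grows quadratically in $x$.
\end{conj}

\begin{rem}
The known lower bounds for the number of generators are much weaker than this would suggest; see Burklund \cite{Bu} for an account of the problem. Oka \cite{O} proved that the $p$-rank of the stable stems is unbounded for $p\geq5$. In \cite{BHLS} it is announced that the failure of the telescope conjecture forces the average rank to be unbounded. To the author's knowledge, the lower bounds obtained so far are at most logarithmic in the stem, at every prime. From above, the May spectral sequence bounds the rank of $\pi_n(\sph)$ by $\exp O((\log n)^3)$ (see \cite{Bu}).
\end{rem}

From now on spectra are $2$-local, and $\rk A=\dim_{\field}(A\otimes\field)$ for an abelian group $A$. The main result is a lower bound of polynomial size.

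\begin{Theorem}\label{main_intro}
Let $Y$ be a non-trivial finite spectrum and let $\varepsilon>0$. For all sufficiently large $x$,
\[
\max_{0<n\leq x}\ \rk\pi_n(Y)\ \geq\ x^{\frac1{12}-\varepsilon}.
\]
In particular, $\pi_n(\sph)$ needs at least $n^{1/13}$ generators for infinitely many $n$.
\end{Theorem}

The image of $J$ is cyclic, and the group $\Theta_n$ of homotopy $n$-spheres maps onto a subgroup of index at most two in the cokernel of $J$ \cite{KM}. Hence:

\begin{Corollary}
For $\varepsilon>0$ and all sufficiently large $x$, there is an $n\leq x$ with $\rk\Theta_n\geq x^{\frac1{12}-\varepsilon}$.
\end{Corollary}

\begin{rem}\
\begin{enumerate}
\item The theorem applies to finite spectra of every chromatic type, with the same exponent.
\item The stems that occur are sparse. No bound on the average rank is obtained, and Conjecture \ref{conj:IWX} remains open.
\item There is no reason to think that the exponent $1/12$ is optimal.
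\end{enumerate}
\end{rem}

Replacing $h_j$ by $h_{j-1}^2$ does not change the internal degree of a monomial. A single bidegree can therefore contain exponentially many monomials of length $k$. One would like to realize them by products of $k$ of the elements $\eta_j$, but the factor $h_1^k$ that appears is zero for $k\geq4$. The strategy is to replace $h_1^k$ by a class with coefficients in a finite spectrum $Z$.
\begin{enumerate}
\item Mahowald's construction works with $\eta$ replaced by a transfer map $\lambda:\Sigma\RP^\infty_+\to\sph$ (Proposition \ref{prop:mahowald}).
\item The $k$th power of $\lambda$ is detected by Real Morava $K$-theory of height about $\log_2k$. This gives a spectrum $Z$ with only $2^{O((\log k)^2)}$ cells, whose Adams $E_2$-term has a gap (Proposition \ref{prop:Z}).
\item A product formula for $\ext$ carries this gap to high stems, where it rules out all incoming differentials (Proposition \ref{prop:product}).
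\item The monomials are linearly independent as soon as their indices are a fixed distance apart (Proposition \ref{prop:independence}). This keeps the stem below $2^{O(k)}$.
\end{enumerate}
The number of cells of $Z$ is negligible compared with the number of classes, so the coefficients can be removed at the end.

The first step is a version with a parameter of the construction of $\eta_j$ by Hunter and Kuhn \cite{HuK}, who map dual Brown--Gitler spectra to projective space. Other families derived from $\eta_j$ go back to Bruner \cite{Br}, and Minami \cite{Mi} relates $\eta_j$ to the double transfer. The non-vanishing of long products of the $h_j$ was studied by Davis \cite{D}. The last two steps use repeated descent along a Frobenius kernel, a device familiar from the cohomology of algebraic groups.

\bigskip
\noindent{\bf Organization of the paper:} Section \ref{sect:background} fixes notation and defines $\lambda$. Section \ref{sect:reduction} gives a more precise theorem and reduces it, and Theorem \ref{main_intro}, to three propositions. The topological one is proved in Section \ref{sect:transfer} and the two algebraic ones in Section \ref{sect:proof}. The Appendix constructs the Mahowald maps.

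\section{Background}\label{sect:background}

Homology has coefficients in $\field$, and $H$ denotes the corresponding Eilenberg--Mac Lane spectrum. The dual of the Steenrod algebra $\cala$ is $\Gamma=\field[\xi_1,\xi_2,\ldots]$, with $|\xi_b|=2^b-1$, $\xi_0=1$ and
\begin{equation}\label{eqn:coproduct}
\Delta\xi_b=\sum_{l=0}^b\xi_{b-l}^{2^l}\otimes\xi_l .
\end{equation}
Comodules are graded left $\Gamma$-comodules that are bounded below.

\begin{nota}
Write $\ext^{s,u}(M)=\ext_\Gamma^{s,u}(\field,M)$ and $\ext^{s,u}=\ext^{s,u}(\field)$. For a spectrum $E$, write $\ext^{s,u}(E)=\ext^{s,u}(H_*E)$. The stem of a class in these groups is $u-s$. The Frobenius of $\Gamma$ induces a ring endomorphism $Sq^0$ of $\ext^{*,*}$, and $Sq^0h_j=h_{j+1}$. The number of ones in the binary expansion of $v$ is $\alpha(v)$.
\end{nota}

For the Adams spectral sequence we follow \cite[Chapter 2]{R}. A map $f:E\to E'$ that is zero in homology has a class $[f]\in\ext^1_\Gamma(H_*E,H_*E')$, given by the homology of its cofibre. For $b\in\pi_*(E)$, let $[b]\in\ext^0(E)$ be the Hurewicz image. If $f_1,\ldots,f_s$ are composable maps that are zero in homology, then $f_s\cdots f_1b$ has Adams filtration at least $s$. It is represented by the Yoneda product $[f_s]\cdots[f_1][b]$, which is thus a permanent cycle, possibly zero.

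Let $X=\Sigma^\infty\RP^\infty_+$. The norm map $\sph_{hC_2}\to\sph^{hC_2}$ for the trivial action is a map $X\to F(X,\sph)$. Denote its adjoint by
\[
\kappa:X\wedge X\longrightarrow\sph .
\]
This has degree two on the bottom cell, so it is zero in homology.

\begin{prop}\label{prop:duality}
Suppose that $R$ has a finite filtration whose quotients are suspensions of a Morava $K$-theory $K(\ell)$, $0<\ell<\infty$. Then $\kappa^{\wedge k}$ induces an equivalence
\[
R\wedge X^{\wedge k}\longrightarrow F(X^{\wedge k},R).
\]
\end{prop}

\begin{proof}
For any spectrum $E$, the map $E\wedge X\to F(X,E)$ induced by $\kappa$ is the norm map, and its cofibre is the Tate spectrum $E^{tC_2}$. Greenlees and Sadofsky \cite{GS} proved that $K(\ell)^{tC_2}=0$. Hence $E^{tC_2}=0$ for all $K(\ell)$-modules $E$, and so for $E=R\wedge X^{\wedge i}$. Apply this to one factor $X$ at a time.
\end{proof}

\begin{defn}
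Let $\iota:S^1\to X$ be the bottom cell of the summand $\Sigma^\infty\RP^\infty$ of $X$, and set
\[
\lambda=\kappa\circ(1\wedge\iota):\Sigma X\longrightarrow\sph .
\]
\end{defn}

The map $\lambda$ is zero in homology. The following is proved in the Appendix.

\begin{prop}\label{prop:mahowald}
For each $j\geq4$ there are maps
\[
\Sigma^{2^j}X\stackrel{e_j}{\longrightarrow}B_j\stackrel{\gamma_j}{\longrightarrow}\sph,
\]
both zero in homology, such that $[\gamma_j][e_j]=h_j[\lambda]$.
\end{prop}

\section{Reduction arguments}\label{sect:reduction}

Fix a non-trivial finite spectrum $Y$. After a suspension, which does not affect Theorem \ref{main_intro}, its cells lie in dimensions $0,\ldots,d$ and $H_0Y\neq0$. Implied constants may depend on $Y$.

\begin{nota}
Let $\calh^{k,v}\subset\ext^{k,v}$ be the subspace spanned by monomials in the classes $h_j$.
\end{nota}

The precise form of the result compares these spaces with homotopy groups.

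\begin{thm}\label{thm:refined}
For each $k\geq2$ there are a finite spectrum $Z$ and an integer $p\geq0$ with the following properties.
\begin{enumerate}
\item The spectrum $Z$ has $2^{O((\log k)^2)}$ cells, their dimensions are $O(k^2)$ in absolute value, and $2^p=O(k^2)$.
\item Let $v>0$ be divisible by $2^g$, where $g\geq1$ and $g+\alpha(v)\geq4k$. Then $\calh^{k,v}$ is isomorphic to a subquotient of $\pi_{2^pv}(Z\wedge Y)$.
\end{enumerate}
\end{thm}

Three propositions are needed. The first supplies $Z$. In its statement, $[\lambda]^k$ stands for the Yoneda product obtained by applying $\lambda$ to each of the $k$ factors $X$ in turn.

\begin{prop}\label{prop:Z}
For each $k\geq2$ there are a finite spectrum $Z$ with $2^{O((\log k)^2)}$ cells, of dimensions $O(k^2)$ in absolute value, and an element $b\in\pi_0(Z\wedge Y\wedge X^{\wedge k})$ such that
\begin{enumerate}
\item the class $a=[\lambda]^k[b]\in\ext^{k,2k}(Z\wedge Y)$ is non-zero;
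\item $\ext^{s,u}(Z\wedge Y)=0$ whenever $s<u<2k$.
\end{enumerate}
\end{prop}

The other two concern only the Steenrod algebra.

\begin{prop}\label{prop:product}
Let $M$ be a finite comodule whose degrees lie strictly between $u-2^p$ and $u+2^p$. Let $v>0$ be divisible by $2^g$, where $g\geq1$. If $2s<g-1+\alpha(v)$, then the map
\[
\ext^{*,u}(M)\otimes\ext^{*,v}\longrightarrow\ext^{*,u+2^pv}(M),\qquad x\otimes y\longmapsto x\cdot(Sq^0)^py,
\]
is surjective in cohomological degree $s$ and injective in cohomological degree $s+1$.
\end{prop}

\begin{prop}\label{prop:independence}
Let $1\leq j_1<\cdots<j_t$ be integers with $j_{i+1}-j_i\geq7$. The $2^t$ products $y_1\cdots y_t$ with $y_i\in\{h_{j_i},h_{j_i-1}^2\}$ are linearly independent in $\ext^{*,*}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:refined}]
Take $Z$, $b$ and $a$ from Proposition \ref{prop:Z}, and put $M=H_*(Z\wedge Y)$. Let $p\geq4$ be the least integer such that $M$ satisfies the hypothesis of Proposition \ref{prop:product} for all $1\leq u\leq2k$. Then (i) holds.

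Let $v$ be as in (ii) and put $w=2^pv$. Proposition \ref{prop:product} applies for all $s\leq2k-1$. Taking $u=2k$ and $s=2k-1$ shows that
\begin{equation}\label{eqn:embedding}
\calh^{k,v}\longrightarrow\ext^{2k,w+2k}(M),\qquad y\longmapsto a\cdot(Sq^0)^py,
\end{equation}
is injective.

The image of (\ref{eqn:embedding}) consists of permanent cycles represented by homotopy classes. Indeed, let $y$ be a monomial and write $(Sq^0)^py=h_{j_1}\cdots h_{j_k}$. Then each $j_i\geq4$ and $\sum2^{j_i}=w$. Compose $b$ with the map $\gamma_{j_i}e_{j_i}$ on the $i$th factor $X$, for each $i$. By Proposition \ref{prop:mahowald}, the resulting element of $\pi_w(Z\wedge Y)$ is represented by
\[
h_{j_1}\cdots h_{j_k}[\lambda]^k[b]=a\cdot(Sq^0)^py .
\]

A differential with target in this bidegree has its source in $\ext^{s,w+s+1}(M)$ for some $0\leq s\leq2k-2$. By Proposition \ref{prop:product} with $u=s+1$, that group is a quotient of
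\[
\bigoplus_{s'\leq s}\ext^{s',s+1}(M)\otimes\ext^{s-s',v}.
\]
Since $s'<s+1<2k$, this is zero by Proposition \ref{prop:Z}(ii). Hence $\calh^{k,v}$ embeds in the $2k$th quotient of the Adams filtration of $\pi_w(Z\wedge Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_intro}]
For an even integer $t>0$, put
\[
k=\frac{3t}2,\qquad g=5t,\qquad v=\sum_{i=0}^{t-1}2^{g+7i}<2^{12t}.
\]
Then $g+\alpha(v)=4k$. Consider the products of Proposition \ref{prop:independence} for the indices $g+7i$. Those in which exactly $t/2$ of the factors are squares lie in $\calh^{k,v}$.

For finitely generated $\mathbb{Z}_{(2)}$-modules, the rank does not increase on passing to subquotients, and it is subadditive in extensions. With $w=2^pv$, Theorem \ref{thm:refined} and the cell filtration of $Z$ therefore give
\[
\frac{2^t}{t+1}\leq\binom{t}{t/2}\leq\rk\pi_w(Z\wedge Y)\leq\sum_{e}\rk\pi_{w-\dim e}(Y),
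\]
where $e$ runs over the cells of $Z$. So there is a constant $C$ such that, for all large even $t$, some $n$ with $0<n\leq Ct^22^{12t}$ satisfies
\[
\rk\pi_n(Y)\geq2^{\,t-C(\log t)^2}.
\]
Given $x$, take the largest even $t$ with $Ct^22^{12t}\leq x$. The right-hand side is then at least $x^{1/12}\,2^{-O((\log\log x)^2)}$.
\end{proof}

\section{The image of the iterated transfer}\label{sect:transfer}

This section proves Proposition \ref{prop:Z}. Fix $k\geq2$, and let $\ell$ be the least integer such that
\[
q:=2^{\ell+1}-2>2k+d.
\]
Thus $q=O(k)$. The homotopy of $K(\ell)$ is $\field$ in the degrees divisible by $q$ and zero otherwise. Its connective cover $\mathsf{k}$ has cohomology $\cala/\cala Q_\ell$, where $Q_\ell$ is the Milnor operation of degree $q+1$.

Let $\sigma$ be the sign representation of $C_2$ and let $\rho=1+\sigma$. We use two constructions from Real cobordism, for which see Hu and Kriz \cite{HK}.
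\begin{enumerate}
\item The Real orientation is an equivariant map $\CP^\infty\to\Sigma^\rho\MUR$, for the action by complex conjugation. It restricts to the unit on $\CP^1=S^\rho$.
\item Real Morava $K$-theory is a $C_2$-spectrum $K_{\mathbb{R}}(\ell)$ with underlying spectrum $K(\ell)$. It receives a map from $\MUR$ that is non-zero on the underlying $\pi_0$.
\end{enumerate}

Regard $K=\Sigma^{k\rho}K_{\mathbb{R}}(\ell)$ as a spectrum with a $C_2$-action. Its connective covers inherit the action. Let $S((k+1)\sigma)$ be the $k$-sphere with the antipodal action.

\begin{defn}
For $f\in\mathbb{Z}$, set
\[
R=F\big(S((k+1)\sigma)_+,K\big)^{hC_2},\qquad R_f=F\big(S((k+1)\sigma)_+,\tau_{\geq2k+fq}K\big)^{hC_2}.
\]
Let $L_f$ be the cofibre of $R_{f+1}\to R_f$.
\end{defn}

The sphere has one free cell in each dimension $0\leq i\leq k$. So $R$ has a finite filtration with quotients $\Sigma^{2k-i}K(\ell)$, and $R_f$ has one with quotients $\Sigma^{2k+fq-i}\mathsf{k}$. In particular $R_f$ is $(k+fq)$-connective, and $R$ is the colimit of the $R_f$ as $f\to-\infty$. The space of self-equivalences of $H$ is contractible, so any action on $H$ is trivial. Hence
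\begin{equation}\label{eqn:layer}
L_f\simeq F(\RP^k_+,\Sigma^{2k+fq}H)\simeq\bigvee_{i=0}^k\Sigma^{2k+fq-i}H.
\end{equation}

\begin{lem}\label{lem:adams}
Let $E$ be a connective spectrum of finite type. The tower $(R_{f+s}\wedge E)_{s\geq0}$ is an Adams resolution of $R_f\wedge E$. Moreover:
\begin{enumerate}
\item $\ext^s(R_f\wedge Y)$ is concentrated in the stems from $k+(f+s)q$ to $2k+d+(f+s)q$;
\item for $s>0$, $\ext^s(R_f\wedge X^{\wedge k})$ is concentrated in stems at most $2k+(f+s+k)q$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $R_f\to L_f$ respects the filtrations given by the cells of the sphere. On each quotient it is a suspension of $\mathsf{k}\to H$, which is injective in homology. The filtration of $L_f$ splits. By induction along the filtration, the connecting homomorphisms in the homology of the filtration of $R_f$ vanish and $H_*R_f\to H_*L_f$ is injective. So $R_{f+1}\to R_f$ is zero in homology. With (\ref{eqn:layer}), this proves the first assertion. Statement (i) already holds for the $E_1$-term $\pi_*(L_{f+s}\wedge Y)$.

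The argument also shows that the comodule $H_*R_f$ has a filtration with quotients $\Sigma^{2k+fq-i}H_*\mathsf{k}$. By change of rings,
\[
\ext^s(\mathsf{k}\wedge X^{\wedge k})\cong\ext^s_{\Lambda(Q_\ell)}(H^*X^{\wedge k},\field).
\]
For $s>0$, this is the dual of the $Q_\ell$-Margolis cohomology of $H^*X^{\wedge k}=\field[x_1,\ldots,x_k]$, with stems raised by $sq$. The Margolis cohomology is $\field[x_1^2,\ldots,x_k^2]/(x_1^{q+2},\ldots,x_k^{q+2})$, whose top degree is $kq$. This gives (ii).
\end{proof}

The inclusion of fixed points $\RP^\infty\subset\CP^\infty$ and the product of $k$ Real orientations give an equivariant map
\[
X^{\wedge k}\longrightarrow(\RP^\infty)^{\wedge k}\longrightarrow(\CP^\infty)^{\wedge k}\longrightarrow\Sigma^{k\rho}\MUR\longrightarrow K.
\]
The action on the source is trivial. We thus obtain a map $c:X^{\wedge k}\to K^{hC_2}\to R$. Choose $y\in\pi_0(Y)$ with non-zero Hurewicz image.

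\begin{lem}\label{lem:euler}
The element $(c\circ\iota^{\wedge k})\wedge y\in\pi_k(R\wedge Y)$ is non-zero.
\end{lem}

\begin{proof}
The circle $\RP^1$ is the fixed set of $\CP^1=S^\rho$. So $c\circ\iota^{\wedge k}$ is given by the inclusion of fixed points $S^k\to S^{k\rho}$ followed by the unit $S^{k\rho}\to K$. The unit lifts equivariantly to $\tau_{\geq2k}K$, and this gives a lift of $c\circ\iota^{\wedge k}$ to $\pi_k(R_0)$. The image of the lift in $\pi_k(L_0)=H^k(\RP^k)$ is the mod $2$ Euler class of $k\sigma$. This is the $k$th power of the generator of $H^1(\RP^k)$, so it is non-zero. Its product with $y$ is non-zero in $\pi_k(L_0\wedge Y)$.

For $f<0$, the homotopy of $L_f\wedge Y$ lies in degrees at most $2k+d-q<0$. Hence $\pi_k(R_0\wedge Y)\to\pi_k(R\wedge Y)$ is an isomorphism, and the result follows.
\end{proof}

\begin{lem}\label{lem:lift}
There is an element $b'\in\pi_0(R_{-k}\wedge X^{\wedge k})$ such that $(1\wedge\lambda^{\wedge k})b'$ maps to $\pm\,c\circ\iota^{\wedge k}$ in $\pi_k(R)$.
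\end{lem}

\begin{proof}
By Proposition \ref{prop:duality}, $c$ corresponds to an element $b''\in\pi_0(R\wedge X^{\wedge k})$. The definition of $\lambda$ gives $(1\wedge\lambda^{\wedge k})b''=\pm\,c\circ\iota^{\wedge k}$. It remains to lift $b''$ to $R_{-k}\wedge X^{\wedge k}$.

For some $f<-k$, the element $b''$ lifts to $R_{f+1}\wedge X^{\wedge k}$. The image of this lift in $\pi_0(R_f\wedge X^{\wedge k})$ has positive Adams filtration. Since $q>2k$, Lemma \ref{lem:adams}(ii) shows that $\ext^s(R_f\wedge X^{\wedge k})$ is zero in stem $0$ for $0<s<-k-f$. The Adams filtration is therefore at least $-k-f$. By the first assertion of Lemma \ref{lem:adams}, the element lifts to $R_{-k}\wedge X^{\wedge k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Z}]
The spectrum $R_{-k}$ is $(k-kq)$-connective and has finite homotopy groups. Give it a minimal cell structure, so that its cells form a basis of its homology, and let $Z$ be its $2k$-skeleton. The dimensions of the cells of $Z$ lie between $k-kq$ and $2k$.

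Put $D=k(q+1)$, which is $O(k^2)$. The homology of $R_{-k}$ is filtered by $k+1$ suspensions of $H_*\mathsf{k}\subset\Gamma$. The part of $\Gamma$ in degrees at most $D$ has dimension at most $(D+1)^{\log_2(D+1)}$. So $Z$ has at most $(k+1)(D+1)^{\log_2(D+1)}$ cells, as required.

The cofibre of $Z\to R_{-k}$ is $2k$-connected. Hence $b'$ lifts to $Z\wedge X^{\wedge k}$; let $b$ be the product of such a lift with $y$. For the same reason,
\[
\ext^{s,u}(Z\wedge Y)\cong\ext^{s,u}(R_{-k}\wedge Y)\qquad\text{for }u\leq2k.
\]

The image of $a$ in $\ext^{k,2k}(R_{-k}\wedge Y)$ represents an element of $\pi_k(R_{-k}\wedge Y)$ that is non-zero, by Lemmas \ref{lem:euler} and \ref{lem:lift}. If $a$ were zero, this element would have Adams filtration greater than $k$, and so would come from $\pi_k(R_1\wedge Y)=0$. This proves (i).

Finally, suppose that $\ext^{s,u}(R_{-k}\wedge Y)\neq0$ with $u>s$. By Lemma \ref{lem:adams}(i),
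\[
k+(s-k)q\leq u-s\leq2k+d+(s-k)q.
\]
Since $q>2k+d$, the second inequality forces $s\geq k$. The first then gives $u\geq2k$. This proves (ii).
\end{proof}

\section{Proof of the main theorem}\label{sect:proof}

It remains to prove Propositions \ref{prop:product} and \ref{prop:independence}. The method is to compute $\ext$ one binary digit of the internal degree at a time. In this section a \emph{complex} is a cochain complex of comodules in non-negative cohomological degrees. The symbol $\Sigma$ shifts the internal degree, and $N[-s]$ is the comodule $N$ placed in cohomological degree $s$.

Let $\Gamma^2\subset\Gamma$ be the sub Hopf algebra of squares. Halving degrees identifies it with $\Gamma$. Let $G=\operatorname{Spec}\Gamma$, with Frobenius kernel $G_1=\operatorname{Spec}\Gamma/(\xi_1^2,\xi_2^2,\ldots)$. For a complex $N$, the two-sided cobar complex
\[
\Gamma^2\otimes\overline{\Gamma}^{\otimes\bullet}\otimes N
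\]
is a complex of cofree $\Gamma^2$-comodules. If $N$ is a comodule, its cohomology is $H^*(G_1;N)$. Since $\Gamma^2$ is evenly graded, this complex splits according to the parity of the internal degree.

\begin{defn}
For $\delta\in\{0,1\}$, let $\Psi_\delta N$ be the summand in the internal degrees $2u+\delta$. It is regraded by $u$ and regarded as a complex of $\Gamma$-comodules.
\end{defn}

The functor $\Psi_\delta$ is exact. It preserves quasi-isomorphisms and the property of having no cohomology below a given degree. It commutes with tensoring by a complex of trivial comodules of internal degree zero. The primitives of the two-sided cobar complex form the cobar complex of $N$, so there is a natural isomorphism
\begin{equation}\label{eqn:digit}
\ext^{s,u}(\Psi_\delta N)\cong\ext^{s,2u+\delta}(N).
\end{equation}
Multiplication by $y\in\ext^{*,*}$ on the left of (\ref{eqn:digit}) corresponds to multiplication by $Sq^0y$ on the right.

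\begin{nota}
Write $N_{>0}$ for the quotient of $N$ by its subcomplex of elements of internal degree at most zero. This defines an exact functor.
\end{nota}

If $N$ lies in non-negative internal degrees, its degree zero part $N_0$ is a subcomplex of trivial comodules, and $H^s(N_0)=\ext^{s,0}(N)$.

By (\ref{eqn:coproduct}), the span $W$ of $\xi_0,\xi_1,\ldots$ is a subcomodule of $\Gamma$. Thus $F(W)$ is a comodule for each strict polynomial functor $F$, in the sense of Friedlander and Suslin \cite{FS}. Functors are taken to have finite-dimensional values on finite-dimensional spaces, so a homogeneous functor has finite length.

\begin{defn}
A \emph{block} of \emph{degree} $m\geq0$ and \emph{offset} $c\in\mathbb{Z}$ is a comodule $\Sigma^cF(W)$, with $F$ homogeneous of degree $m$. Its \emph{size} is $\max(m,c)$.
\end{defn}

\begin{lem}\label{lem:blocks}
Let $N$ be a block of degree $m$ and offset $c$.
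\begin{enumerate}
\item The comodule $H^i(\Psi_\delta N)$ has a finite filtration by blocks, whose degrees $m'$ and offsets $c'$ satisfy
\[
m'\leq m+i,\qquad\frac{c-\delta}2\leq c'\leq\frac{c+m'-\delta}2 .
\]
If $i=0$ and $m>0$, the filtration can be chosen so that $m'<m$ throughout.
\item If $c=0$, then $H^i(\Psi_0(N_{>0}))$ has a finite filtration by blocks with $1\leq c'\leq m'\leq m+i$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $N=\Sigma^cF(W)$ and $W=\field\xi_0\oplus W'$, where $W'$ is spanned by the $\xi_b$ with $b\geq1$. The group scheme of unitriangular automorphisms of $W$ is $U=T\rtimes U'$. Here $U'$ is the unitriangular group of $W'$, and $T$ is the vector group of linear maps from $W'$ to the line on $\xi_0$. By (\ref{eqn:coproduct}), the map $G\to U$ identifies $G_1$ with the Frobenius kernel $T_1$ of $T$, which is normal in $U$. Hence the action of $G$ on
\[
H^i(G_1;F(W))=H^i(T_1;F(W))
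\]
extends to $U$, and also to the group of scalars acting on $W'$. Weights will refer to these scalars.

The cobar complex of $T_1$ with coefficients in $F(W)$ is natural in $W'$. So the weight $m'$ part of its $i$th cohomology is $F_{i,m'}(W')$, for a strict polynomial functor $F_{i,m'}$ of degree $m'$. The increasing filtration by weights is $U$-stable and $T$ acts trivially on its quotients, both for $F(W)$ and for its cohomology. Since $H^i(T_1;\field)=S^i(W')$ has weight $i$, we have $F_{i,m'}=0$ for $m'>m+i$.

The coaction of $W'=W/\field\xi_0$ takes values in $\Gamma^2\otimes W'$, and $\xi_b\mapsto\xi_{b-1}$ identifies $W'$ with the suspension of the double of $W$. So $\Sigma^cF_{i,m'}(W')$ contributes to $H^i(\Psi_\delta N)$ exactly when $c+m'\equiv\delta\pmod2$, and it then gives the block
\[
\Sigma^{(c+m'-\delta)/2}F_{i,m'}(W).
\]
This proves the first assertion of (i). The comodule $F(W)_{>0}$ is the quotient of $F(W)$ by its weight zero part. The same argument applies to it, and only weights $m'\geq1$ occur. This proves (ii).

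Now let $i=0$ and $m>0$. The functor $F'=F_{0,m}$ is a subfunctor of $F$: its value on $V$ consists of the elements of $F(V)\subset F(\field\oplus V)$ fixed by $T_1$. Thus every linear form $\varphi:V\to\field$, regarded as an element of the Lie algebra $\mathfrak{gl}(\field\oplus V)$, annihilates $F'(V)$. Compose with the map $\field\oplus V\to V$ that is the identity on $V$ and sends $1$ to a vector $z$. This shows that the endomorphism $z\varphi\in\mathfrak{gl}(V)$ annihilates $F'(V)$. So $\mathfrak{gl}(V)$ acts trivially on $F'(V)$ for all $V$. The polynomial maps that define $F'$ then have zero derivative, so they are polynomials in the squares of the coordinates. In other words, $F'$ is zero or is the Frobenius twist of a functor $F''$ of degree $m/2$.

If $F'=0$, the weight filtration has the required property. Otherwise, $F'(W)$ is a $U$-submodule of $H^0(T_1;F(W))$, and it is the double of $F''(W)$. It contributes either zero or the block $\Sigma^{(c-\delta)/2}F''(W)$, of degree $m/2$. It contains the whole weight $m$ part $F'(W')$. Filtering the quotient by weights, as above, therefore gives blocks of degree less than $m$.
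\end{proof}

Lemma \ref{lem:blocks}(i) has the following consequence. Suppose that $N$ has size at most $\mu$. Then the blocks in $H^i(\Psi_\delta N)$ have size at most $\mu+i$. If $i=0$ and $\mu\geq1$, they have size at most $\mu-1$, since $m'\leq\mu-1$ and $c'\leq(2\mu-1)/2$. The next definition records this balance between size and cohomological degree.

\begin{defn}
For integers $e$ and $c$, a complex belongs to $\calc(e,c)$ if, for every $L$, it can be built by quasi-isomorphisms and finitely many extensions from
\begin{enumerate}
\item complexes with no cohomology in degrees less than $L$;
\item complexes $N[-s]$, where $N$ is a block of size at most $2s-e$ and offset at least $c$.
\end{enumerate}
\end{defn}

These classes decrease as $e$ or $c$ increases, and $\field$ belongs to $\calc(0,0)$. Sizes are non-negative, so
\begin{equation}\label{eqn:vanishing}
H^s(C)=0\qquad\text{for }C\in\calc(e,c)\text{ and }2s<e.
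\end{equation}

\begin{lem}\label{lem:level}
Let $C$ be a complex.
\begin{enumerate}
\item If $C\in\calc(e,0)$, then $\Psi_0C\in\calc(e,0)$ and $\Psi_1C\in\calc(e+1,0)$.
\item If $C\in\calc(e,1)$, then $\Psi_0C\in\calc(e+1,1)$.
\item If $C\in\calc(e,0)$, then $\Psi_0(C_{>0})\in\calc(e,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
By the formal properties of $\Psi_\delta$ and $(-)_{>0}$, we may suppose that $C=N[-s]$, where $N$ is a block of size at most $\mu=2s-e$. A complex is built from its cohomology groups in degrees less than $L$ and a complex with no cohomology in those degrees. So it is enough to examine the blocks given by Lemma \ref{lem:blocks}. The bounds on their offsets follow from that lemma, because offsets are integers.

A block in cohomological degree $s+i$ has size at most $\mu+i=2(s+i)-e-i$. This proves the first assertion of (i). It also proves (iii), by Lemma \ref{lem:blocks}(ii) if $N$ has offset zero, and because $N_{>0}=N$ otherwise.

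For the two remaining assertions, the same bound suffices when $i\geq1$. When $i=0$ and $\mu\geq1$, the size is at most $\mu-1=2s-(e+1)$. The case $\mu=0$ cannot occur in (ii). In (i) it means that $N$ is trivial and of internal degree zero, and then $H^0(\Psi_1N)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:product}]
The complex $C=\Psi_0^p(\Sigma^{-u}M)$ lies in non-negative internal degrees. By (\ref{eqn:digit}),
\[
H^*(C_0)=\ext^{*,u}(M),\qquad\ext^{*,v}(C)=\ext^{*,u+2^pv}(M).
\]
The map $\ext^{*,*}(C_0)\to\ext^{*,*}(C)$ is linear over $\ext^{*,*}$. In internal degree $v$ it is therefore the map of the proposition. By the long exact sequence, it suffices to show that $\ext^{s,v}(C_{>0})=0$ for $2s<g-1+\alpha(v)$.

The comodule $\Sigma^{-u}M$ is filtered by blocks $\Sigma^c\field$ with $|c|<2^p$. Apply Lemma \ref{lem:blocks}(i) repeatedly. By induction on $r$, the blocks that arise in cohomological degree $s$ after $r$ applications of $\Psi_0$ satisfy
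\[
m\leq s,\qquad-2^{p-r}<c<2^{p-r}+s.
\]
Taking $r=p$ shows that $C\in\calc(0,0)$.

Lemma \ref{lem:level}(iii) and (ii) now give $\Psi_0^g(C_{>0})\in\calc(g-1,1)$. Apply the functors $\Psi_\delta$ for the binary digits $\delta$ of $v/2^g$, from the lowest to the highest. By Lemma \ref{lem:level}(i), the result is a complex $C'\in\calc(g-1+\alpha(v),0)$. By (\ref{eqn:digit}), $\ext^{s,v}(C_{>0})=\ext^{s,0}(C')$. This vanishes in the required range by (\ref{eqn:vanishing}).
\end{proof}

In Proposition \ref{prop:product}, the run of zeros must be long compared with the total cohomological degree. For Proposition \ref{prop:independence}, the runs have fixed length. The reason this suffices is that each run raises the vanishing bound by three, while each factor $y_i$ has cohomological degree at most two.

\begin{proof}[Proof of Proposition \ref{prop:independence}]
Put $p_0=0$ and $p_i=j_i+1$, and let $\Phi_i=\Psi_1\Psi_0^{\,j_i-p_{i-1}}$. For $0\leq l<i\leq t$, set
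\[
S_{l,i}=\Phi_i\cdots\Phi_{l+1}\field,\qquad C_{l,i}=(S_{l,i})_0 .
\]
These complexes lie in non-negative internal degrees. By (\ref{eqn:digit}), $H^*(C_{l,i})$ is the part of $\ext^{*,*}$ of internal degree $\sum_{l<m\leq i}2^{j_m-p_l}$.

For $l<m<i$, apply $\Phi_i\cdots\Phi_{m+1}$ to the inclusion $C_{l,m}\subset S_{l,m}$. This gives injective chain maps
\[
C_{l,m}\otimes S_{m,i}\longrightarrow S_{l,i},\qquad C_{l,m}\otimes C_{m,i}\longrightarrow C_{l,i},
\]
which we write as products. They are strictly associative. As in the previous proof, the second one induces $x\otimes y\mapsto x\cdot(Sq^0)^{p_m-p_l}y$ in cohomology. The group $H^*(C_{i-1,i})$ contains the non-zero classes
\[
z_{i,1}=h_{j_i-p_{i-1}},\qquad z_{i,2}=h_{j_i-p_{i-1}-1}^2,
\]
of cohomological degrees one and two \cite{A}. The classes in the proposition are the products $z_{1,\epsilon_1}\cdots z_{t,\epsilon_t}\in H^*(C_{0,t})$, for $\epsilon\in\{1,2\}^t$.

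\smallskip
\emph{The indecomposables.} Set
\[
D_{l,i}=\sum_{l<m<i}C_{l,m}\cdot S_{m,i},\qquad P_{l,i}=S_{l,i}/D_{l,i}.
\]
Then $P_{l,l+1}=S_{l,l+1}$, which belongs to $\calc(1,0)$ by Lemma \ref{lem:level}(i). For $i\geq l+2$ we have $D_{l,i}=\Phi_i(D_{l,i-1}+C_{l,i-1})$. By exactness,
\[
P_{l,i}=\Phi_i\big((P_{l,i-1})_{>0}\big).
\]
Here $\Phi_i$ consists of at least six functors $\Psi_0$ followed by $\Psi_1$. Use Lemma \ref{lem:level}(iii) for the first $\Psi_0$, part (ii) for the others, and part (i) for $\Psi_1$. By induction, $P_{l,i}\in\calc(6r-5,0)$, where $r=i-l$. If $r\geq2$, then $2(2r-1)<6r-5$. So (\ref{eqn:vanishing}) gives
\begin{equation}\label{eqn:indec}
H^s(P_{l,i})=0\qquad\text{for }i-l\geq2\text{ and }s<2(i-l).
\end{equation}

Choose a graded vector space complement $V_{l,m}$ to $(D_{l,m})_0$ in $C_{l,m}$. Filter $D_{l,i}$ by the partial sums in its definition. By exactness, the quotient that belongs to the index $m$ is
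\[
\Phi_i\cdots\Phi_{m+1}\big((D_{l,m}+C_{l,m})/D_{l,m}\big)=(P_{l,m})_0\otimes S_{m,i}.
\]
Hence multiplication is an isomorphism of graded vector spaces
\begin{equation}\label{eqn:free}
\bigoplus_{l<m<i}V_{l,m}\otimes C_{m,i}\stackrel{\cong}{\longrightarrow}(D_{l,i})_0 .
\end{equation}

\smallskip
\emph{The dual classes.} Fix $\epsilon\in\{1,2\}^t$. By induction on $i-l$, we construct chain maps
\[
\varphi:C_{l,i}\longrightarrow\field[-(\epsilon_{l+1}+\cdots+\epsilon_i)]
\]
such that $\varphi(xy)=\varphi(x)\varphi(y)$ for $x\in C_{l,m}$ and $y\in C_{m,i}$. On $C_{i-1,i}$, choose any chain map that takes the value $1$ on $z_{i,\epsilon_i}$.

Let $i-l\geq2$. Use (\ref{eqn:free}) to define $\varphi$ on $(D_{l,i})_0$ by $\varphi(xy)=\varphi(x)\varphi(y)$ for $x\in V_{l,m}$. The same formula holds for $x=x'x''$ with $x'\in V_{l,m'}$ and $x''\in C_{m',m}$, by associativity and the inductive hypothesis. So it holds for all $x\in C_{l,m}$. In particular, $\varphi$ is a chain map on $(D_{l,i})_0$.

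Put $s=\epsilon_{l+1}+\cdots+\epsilon_i$, so that $s\leq2(i-l)$. By (\ref{eqn:indec}), $H^{s-1}(C_{l,i}/(D_{l,i})_0)=0$. Hence an element of $(D_{l,i})_0$ of cohomological degree $s$ that bounds in $C_{l,i}$ already bounds in $(D_{l,i})_0$. Thus $\varphi$ extends to a linear form that vanishes on the boundaries of $C_{l,i}$. This completes the induction.

The resulting form on $H^*(C_{0,t})$ takes the value $\prod_i\varphi(z_{i,\epsilon'_i})$ on $z_{1,\epsilon'_1}\cdots z_{t,\epsilon'_t}$. This is $1$ if $\epsilon'=\epsilon$, and it is zero otherwise for reasons of degree. Since $\epsilon$ was arbitrary, the products are linearly independent.
\end{proof}

\appendix
\section{The Mahowald maps}

For $m\geq1$, let $B(m)$ be the Brown--Gitler spectrum with cohomology $\cala/\cala\{\chi(Sq^i):i>m\}$. If $m$ is a power of two, it is a finite spectrum with cells in dimensions $0,\ldots,2m-1$ and a single top cell. For $j\geq4$, put
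\[
B_j=\Sigma^{7\cdot2^{j-3}}B(2^{j-4}),
\]
and let $\pi_j:B_j\to S^{2^j-1}$ be the projection to the top cell. Two published results are used.
\begin{enumerate}
\item For a CW-complex $E$, the map $B(m)_n(E)\to H_n(E)$ is surjective when $n\leq2m+1$ \cite{BG}.
\item There is a map $\gamma_j:B_j\to\sph$ such that $Sq^{2^j}$ is non-zero on the degree zero class of its cofibre. Mahowald \cite{M} constructs this map on a stable summand of $\Omega^2S^9$, and Brown and Peterson \cite{BP} identify that summand with $B_j$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:mahowald}]
The map $\gamma_j$ is zero in homology for reasons of degree. The cohomology of its cofibre vanishes in degrees $1,\ldots,2^{j-1}$ and above degree $2^j$. So the submodule generated by the degree zero class is spanned by that class and the top class, and it is the extension $h_j$. This means that $[\gamma_j]$ is the pullback of $h_j$ along $H_*(\pi_j)$.

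Let $n=2^{j-3}$ and let
\[
T_j=\Sigma^{2^j}F(B_j,\sph)=\Sigma^nF(B(n/2),\sph).
\]
The cells of $T_j$ lie in dimensions $1,\ldots,n$, and its bottom cell $S^1\to T_j$ is dual to $\pi_j$. By (i), the generator of $H_n(\RP^\infty)$ lifts to $B(n/2)_n(\RP^\infty)$. The adjoint of a lift is a map $\theta:T_j\to\Sigma^\infty\RP^\infty$ with $\theta^*(x^n)\neq0$, where $x$ generates $H^1(\RP^\infty)$. Since $x^n=Sq^{n/2}\cdots Sq^2Sq^1x$, we have $\theta^*(x)\neq0$. As $\pi_1(\Sigma^\infty\RP^\infty)$ has order two, $\theta$ restricts to $\iota$ on the bottom cell.

Let $e_j:\Sigma^{2^j}X\to B_j$ be the adjoint of
\[
X\wedge T_j\xrightarrow{\ 1\wedge\theta\ }X\wedge X\xrightarrow{\ \kappa\ }\sph .
\]
It is zero in homology because $\kappa$ is. The composite $\pi_je_j$ is adjoint to the restriction of this map to $X\wedge S^1$, so it is a suspension of $\lambda$. Therefore
\[
[\gamma_j][e_j]=h_j[\pi_je_j]=h_j[\lambda].\qedhere
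\]
\end{proof}

\begin{thebibliography}{BHLS}

\bibitem[A]{A} J. F. Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. \textbf{72} (1960), 20--104.

\bibitem[BG]{BG} E. H. Brown, Jr. and S. Gitler, \emph{A spectrum whose cohomology is a certain cyclic module over the Steenrod algebra}, Topology \textbf{12} (1973), 283--295.

\bibitem[BP]{BP} E. H. Brown, Jr. and F. P. Peterson, \emph{On the stable decomposition of $\Omega^2S^{r+2}$}, Trans. Amer. Math. Soc. \textbf{243} (1978), 287--298.

\bibitem[Br]{Br} R. R. Bruner, \emph{An infinite family in $\pi_*S^0$ derived from Mahowald's $\eta_j$ family}, Proc. Amer. Math. Soc. \textbf{82} (1981), 637--639.

\bibitem[Bu]{Bu} R. Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A. Senger, arXiv:2203.00670.

\bibitem[BHLS]{BHLS} R. Burklund, J. Hahn, I. Levy and T. M. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

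\bibitem[Cu]{Cu} E. B. Curtis, \emph{The Dyer--Lashof algebra and the $\Lambda$-algebra}, Illinois J. Math. \textbf{19} (1975), 231--246.

\bibitem[D]{D} D. M. Davis, \emph{An infinite family in the cohomology of the Steenrod algebra}, J. Pure Appl. Algebra \textbf{21} (1981), 145--150.

\bibitem[FS]{FS} E. M. Friedlander and A. Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. \textbf{127} (1997), 209--270.

\bibitem[GS]{GS} J. P. C. Greenlees and H. Sadofsky, \emph{The Tate spectrum of $v_n$-periodic complex oriented theories}, Math. Z. \textbf{222} (1996), 391--405.

\bibitem[HHR]{HHR} M. A. Hill, M. J. Hopkins and D. C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. \textbf{184} (2016), 1--262.

\bibitem[HK]{HK} P. Hu and I. Kriz, \emph{Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology \textbf{40} (2001), 317--399.

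\bibitem[HP]{HP} N. H. V. H{\uhorn}ng and G. Powell, \emph{The $\cala$-decomposability of the Singer construction}, J. Algebra \textbf{517} (2019), 186--206.

\bibitem[HuK]{HuK} D. J. Hunter and N. J. Kuhn, \emph{Mahowaldean families of elements in stable homotopy groups revisited}, Math. Proc. Cambridge Philos. Soc. \textbf{127} (1999), 237--251.

\bibitem[IWX]{IWX} D. C. Isaksen, G. Wang and Z. Xu, \emph{Stable homotopy groups of spheres}, Proc. Natl. Acad. Sci. USA \textbf{117} (2020), 24757--24763.

\bibitem[KM]{KM} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[LZ]{LZ} J. Lannes and S. Zarati, \emph{Sur les foncteurs d\'eriv\'es de la d\'estabilisation}, Math. Z. \textbf{194} (1987), 25--59.

\bibitem[M]{M} M. Mahowald, \emph{A new infinite family in ${}_2\pi_*^s$}, Topology \textbf{16} (1977), 249--256.

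\bibitem[Mi]{Mi} N. Minami, \emph{The iterated transfer analogue of the new doomsday conjecture}, Trans. Amer. Math. Soc. \textbf{351} (1999), 2325--2351.

\bibitem[O]{O} S. Oka, \emph{Small ring spectra and $p$-rank of the stable homotopy of spheres}, Contemp. Math. \textbf{19} (1983), 267--308.

\bibitem[OAI]{OAI} OpenAI, \emph{The stable Hurewicz image of the sphere at two}, preprint (2026), github.com/openai/math.

\bibitem[R]{R} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, second edition, AMS Chelsea Publishing, 2004.

\bibitem[S]{S} W. M. Singer, \emph{The transfer in homological algebra}, Math. Z. \textbf{202} (1989), 493--523.

\end{thebibliography}

\end{document}
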